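# The minimax rate for estimating the eigenvalues of a covariance matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors and for every sample size $n$ and dimension $p$, how accurately the eigenvalues of a covariance matrix $\Sigma$ can be estimated. With no assumption on $\Sigma$, the optimal $\ell_1$ error relative to $\operatorname{tr}\Sigma$ is $\min\{1,\sqrt{p/n}/\log p\}$. Thus $\Theta(p/(\epsilon^2\log^2p))$ samples are necessary and sufficient for small relative error $\epsilon$. If $\|\Sigma\|\le1$, the optimal error per eigenvalue is $\log(1+\sqrt{p/n})/\log p$. The upper bounds need only a fourth-moment condition, and the lower bounds hold for Gaussian data.

## 1. Introduction

We observe i.i.d. vectors $x_1,\dots,x_n\in\mathbb R^p$ with $\mathbb E xx^\top=\Sigma$. We want to estimate the vector $\lambda=(\lambda_1\ge\dots\ge\lambda_p)$ of eigenvalues of $\Sigma$. Write
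$$S=\frac1n\sum_kx_kx_k^\top,\qquad T=\operatorname{tr}\Sigma .$$
We assume that, for some $K\ge2$,
$$\operatorname{Var}(x^\top Ax)\le K\operatorname{tr}(A\Sigma A\Sigma)\quad\text{for all real symmetric }A.\tag{A}$$
This holds if $x=Bg$ and the entries of $g$ are independent with mean $0$, variance $1$ and fourth moment at most $K+1$. In particular, it holds for centered Gaussian vectors.

Throughout, $n\ge1$ and $p\ge2$. Constants $C$ depend only on $K$, and constants $c>0$ are absolute.

### Previous results

The sample eigenvalues have relative $\ell_1$ error of order $\min\{1,\sqrt{p/n}\}$ already for $N(0,I)$ data. El Karoui [8] and Ledoit and Wolf [10] gave estimators that are consistent when $p/n$ converges, without rates. Mestre [15] and Bai, Chen and Yao [2] treated spectra with a fixed number of distinct values.

The best general bound I know is due to Kong and Valiant [9, Theorem 2]. Suppose $\|\Sigma\|\le1$ and $g$ has i.i.d. entries with fourth moment $\beta$. For each $k\geq1$ they give an estimator with
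$$\frac1p\mathbb E\|\hat\lambda-\lambda\|_1\lesssim(6k)^{3k+1}\beta^{k/2}\Big(\frac{p^{k/2-1}}{n^{k/2}}+\frac{1+p^{1/4-1/(2k)}}{\sqrt n}\Big)+\frac1k+\frac1p .$$
For $n\asymp p$ this gives $\log\log p/\log p$.

On the lower-bound side, estimating a fixed moment $\operatorname{tr}\Sigma^k$ requires $n\gtrsim p^{1-2/k}$ [12; 9, Corollary 1]. Deitmar [7] estimates $p^{-1}\operatorname{tr}f(\Sigma)$ at rate $n^{-1+\epsilon}$ when $n\asymp p$ and $f$ is holomorphic on a large enough domain. He also gives numerical evidence that the spectral distribution function cannot be estimated faster than $1/\log n$.

The analogous problem for quantum states, which has a different observation model, was recently solved [3]. For covariance matrices, to my knowledge, the minimax rate was unknown even for Gaussian data with $n=p$.

### New results

Put
$$\varepsilon^{\rm tr}_{n,p}=\min\Big\{1,\frac{\sqrt{p/n}}{\log p}\Big\},\qquad \varepsilon^{\rm op}_{n,p}=\frac{\log(1+\sqrt{p/n})}{\log p}.$$

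**Theorem 1 (arbitrary covariance).** There is an explicit estimator $\hat\lambda$, depending only on $n$, $p$ and the eigenvalues of $S$, such that for every distribution satisfying (A),
$$\mathbb E\Big(\sum_i\big(\hat\lambda_i^{1/2}-\lambda_i^{1/2}\big)^2\Big)^{1/2}\le C\sqrt T\,\varepsilon^{\rm tr}_{n,p},\qquad \mathbb E\|\hat\lambda-\lambda\|_1\le CT\,\varepsilon^{\rm tr}_{n,p}.$$

**Theorem 2 (bounded covariance).** There is an estimator such that, under (A) and $\|\Sigma\|\le1$,
$$\frac1p\mathbb E\|\hat\lambda-\lambda\|_1\le\frac1{\sqrt p}\mathbb E\|\hat\lambda-\lambda\|_2\le C\varepsilon^{\rm op}_{n,p}.$$

**Theorem 3 (optimality).** For $N(0,\Sigma)$ data, every estimator satisfies
$$\sup_{\operatorname{tr}\Sigma\le1}\mathbb E\|\hat\lambda-\lambda\|_1\ge c\,\varepsilon^{\rm tr}_{n,p},\qquad \sup_{\frac12I\preceq\Sigma\preceq I}\frac1p\mathbb E\|\hat\lambda-\lambda\|_1\ge c\,\varepsilon^{\rm op}_{n,p}.$$

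These results compare with earlier work as follows.

- For $n\asymp p$ the rate is exactly $1/\log p$. On $[0,1]$ the Kolmogorov distance dominates the Wasserstein distance $W_1$, so Theorem 3 proves the barrier suggested in [7].
- For all $n\ge p$, the sample eigenvalues are suboptimal by a factor of order $\log p$.
- Relative error $o(1)$ is attainable from $o(p)$ samples with no assumption on $\Sigma$. The threshold is $p/\log^2p$. The corresponding threshold for sorted probability vectors is $p/\log p$ [18].
- When $n\le p/(\log p)^a$ for a fixed $a>0$, the $\ell_1$ bound of [9] already has order $\varepsilon^{\rm op}_{n,p}$. Theorem 3 shows that it is optimal there.

The constants are not optimized, and I make no claim about performance in small dimensions.

### Method and credit

The starting point is the idea behind Meng, Cao and Wang's estimator of the out-of-sample Sharpe ratio [14]. The ridge resolvent $(S+Q)^{-1}$ behaves like $(\kappa\Sigma+Q)^{-1}$ [17], and the scalar $\kappa$ is observable as
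$$1-\tfrac1n\operatorname{tr}S(S+Q)^{-1}.$$
They show that this correction survives diverging eigenvalues when $\operatorname{tr}\Sigma/p$ is bounded, with restrictions on the spikes if $p\ge n$.

We take $Q=-\xi^2I$ with $\xi$ complex. For traces of resolvents, we prove that the correction holds for every $\Sigma$, with a dimension-free error, once $\operatorname{Im}\xi\gtrsim\sqrt{T/n}$. This gives the counting function of the numbers $\sqrt{\lambda_i}$, blurred by a Cauchy kernel of width about $\sqrt{T/n}$. Deconvolution then gains a factor $\log p$.

Several ingredients are borrowed. Empirical calibration of complex resolvents appears in [7, 13, 15]. The reduction of free deconvolution to Cauchy deconvolution is from [1], and band-limited kernels are standard in Wasserstein deconvolution [6]. We use Lindeberg's replacement method as in [5].

The lower bound uses moment-matching priors [4, 11], interlacing Chebyshev nodes [9], and the likelihood of a single uniformly oriented spike [16]. A hybrid argument reduces our full-rank problem to that rank-one problem.

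## 2. A calibrated log-determinant

Write $\xi=u+iy$ with $y>0$, and put $z=\xi^2\notin[0,\infty)$. For $\ell\ge0$ let $d_\ell^2=(\sqrt\ell-|u|)^2+y^2$. The factorization $\ell-z=(\sqrt\ell-\xi)(\sqrt\ell+\xi)$ gives
$$|\ell-z|^2\ge(\ell+|\xi|^2)\,d_\ell^2\ge y^2|\xi|^2,\qquad d_\ell^{-2}\le y^{-2},\qquad\int_{\mathbb R}d_\ell^{-2}\,du\le\frac{2\pi}y.\tag{1}$$

For $M\succeq0$ with eigenvalues $\ell_i$, define, using principal branches,
$$\kappa_M(\xi)=1-\frac1n\operatorname{tr}M(M-\xi^2)^{-1},\qquad\Phi_M(\xi)=\sum_i\log(1-\ell_i/\xi^2).$$
Both functions are holomorphic in the upper half-plane, and
$$\kappa_M=1-\frac pn-\frac{\xi^2}n\operatorname{tr}(M-\xi^2)^{-1},\qquad|\kappa_M-1|\le\frac{\operatorname{tr}M}{ny|\xi|},\qquad\Phi_M'=\frac{2n}\xi(\kappa_M-1).\tag{2}$$

Our estimators output $0$ if $S=0$, so the case $T=0$ is trivial. Put
$$\sigma=\sqrt{T/n},\qquad\hat\sigma=\sqrt{\operatorname{tr}S/n},\qquad\mathcal G=\{T/2\le\operatorname{tr}S\le2T\}.$$
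By (A),
$$\operatorname{Var}(\operatorname{tr}S)\le KT^2/n,\qquad\mathbb P(\mathcal G^c)\le4K/n.\tag{3}$$

**Calibration.** Let $\psi(\xi)=\xi\,\kappa_S(\xi)^{-1/2}$. If $y\ge2\hat\sigma$, then $|\kappa_S-1|\le1/4$. Hence $|\kappa_S^{-1/2}-1|\le|\kappa_S-1|$, and so $|\psi(\xi)-\xi|\le\hat\sigma^2/y$. Cauchy's estimate on a disc of radius $y/2$ gives $|\psi'-1|\le1/4$ for $y\ge4\hat\sigma$.

Thus, for $\operatorname{Im}\zeta>5\hat\sigma$, the map $\xi\mapsto\zeta+\xi-\psi(\xi)$ is a contraction of the half-plane $\{y\ge4\hat\sigma\}$. Its fixed point $\xi(\zeta)$ is holomorphic in $\zeta$ and satisfies
$$\psi(\xi(\zeta))=\zeta,\qquad|\xi(\zeta)-\zeta|\le\hat\sigma/4 .$$
Define the statistic
$$\hat\Phi(\zeta)=\Phi_S(\xi)-n(\kappa-1-\log\kappa),\qquad\text{where }\xi=\xi(\zeta),\ \kappa=\kappa_S(\xi).$$
For fixed data, $\hat\Phi(\zeta)=O(|\zeta|^{-2})$ as $|\zeta|\to\infty$.

**Proposition 4.** Let $\Delta=\hat\Phi-\Phi_\Sigma$. On $\mathcal G$ put
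$$\mathcal E=\frac1\sigma\sup_{\eta\ge8\sigma}\int_{\mathbb R}|\Delta(u+i\eta)|^2\,du,$$
and put $\mathcal E=0$ off $\mathcal G$. Then $\mathbb E\,\mathcal E\le C$.

The bound does not depend on $n$, $p$ or $\Sigma$. It follows from the next lemma, which is proved in Section 3.

**Lemma 5.** Suppose $T=n$, and let
$$\rho(\xi)=\xi\operatorname{tr}\big[(S-\xi^2)^{-1}-(\kappa_S(\xi)\Sigma-\xi^2)^{-1}\big].$$
For $y\ge4$, $\rho$ is well defined on $\mathcal G$, and
$$\mathbb E\,\mathbf 1_{\mathcal G}\int_{\mathbb R}|\rho(u+iy)|^2\,du\le Cy^{-3}.$$

*Proof of Proposition 4.* By scaling, take $T=n$, and work on $\mathcal G$. Then $5\hat\sigma<8$, so $\Delta$ is defined for $\operatorname{Im}\zeta\ge8$.

Since $\zeta^2=\xi^2/\kappa$, (2) gives
$$d\hat\Phi=n(\kappa-1)\Big(\frac{2\,d\xi}\xi-\frac{d\kappa}\kappa\Big)=2n(\kappa-1)\frac{d\zeta}\zeta .$$
Also $\zeta^2(\Sigma-\zeta^2)^{-1}=\xi^2(\kappa\Sigma-\xi^2)^{-1}$. Using (2) again,
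$$\Delta'(\zeta)=\frac{2n}\zeta\big(\kappa_S(\xi)-\kappa_\Sigma(\zeta)\big)=-2\kappa^{1/2}\rho(\xi).$$

The function $\Delta$ vanishes at infinity. Integrating vertically and applying Cauchy–Schwarz gives, for $\eta\ge8$,
$$|\Delta(u+i\eta)|^2\le C\int_8^\infty t^{3/2}|\Delta'(u+it)|^2\,dt .$$
Integrate over $u$ and change variables from $\zeta$ to $\xi(\zeta)$. This map is injective, moves points by less than $1$, and satisfies $|d\zeta/d\xi|\le5/4$. Therefore
$$\mathcal E\le C\,\mathbf 1_{\mathcal G}\int_7^\infty y^{3/2}\int_{\mathbb R}|\rho(u+iy)|^2\,du\,dy .$$
By Lemma 5, the expectation is at most $C\int_7^\infty y^{-3/2}dy$. ∎

## 3. Proof of Lemma 5

Here $T=n$ and $y\ge4$. Let $G=(S-z)^{-1}$ and $m=\xi\operatorname{tr}G$. Let $m_0$ and $\kappa_0$ be the expectations of $m$ and $\kappa_S$ for a Gaussian sample with covariance $\Sigma$.

In Steps 1 and 2 the $x_k$ are independent and satisfy (A) with the same $\Sigma$, but they may have different laws. Put
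$$S_k=S-x_kx_k^\top/n,\qquad G_k=(S_k-z)^{-1},\qquad v_k(\xi)=\tfrac1n\mathbb E\|G_k\Sigma\|_F^2 .$$

**Step 1: an a priori bound.** We claim that
$$v_k\le Cy^{-2},\qquad\int v_k\,du\le Cy^{-1}.\tag{4}$$
Let $(\ell_i,e_i)$ be the eigenpairs of $S_k$. By (1) and $|\xi|\ge1$,
$$\|G_k\Sigma\|_F^2=\sum_i\frac{|\Sigma e_i|^2}{|\ell_i-z|^2}\le2\sum_i\frac{\ell_i^2+|(\Sigma-S_k)e_i|^2}{(\ell_i+|\xi|^2)\,d_{\ell_i}^2}\le2\sum_i\frac{\ell_i+|(\Sigma-S_k)e_i|^2}{d_{\ell_i}^2}.$$
The last numerators do not depend on $\xi$, and they sum to $\operatorname{tr}S_k+\|\Sigma-S_k\|_F^2$.

We have $\mathbb E\operatorname{tr}S_k\le n$. By (A), $\mathbb E|x_j|^4\le(1+K)n^2$, so
$$\mathbb E\|\Sigma-S_k\|_F^2\le n^{-2}\|\Sigma\|_F^2+n^{-2}\sum_{j\ne k}\mathbb E|x_j|^4\le(1+K)n .$$
Now (4) follows from (1).

**Step 2: the effect of one observation.** By the Sherman–Morrison formula,
$$\delta:=\xi\operatorname{tr}(G_k-G)=\frac r{1+q},\qquad q=\frac{x_k^\top G_kx_k}n,\qquad r=\frac{\xi\,x_k^\top G_k^2x_k}n .$$
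The eigenvalues of $S$ and $S_k$ interlace. Substituting $\ell=a^2$ and using (1), we get the deterministic bound
$$|\delta|\le\int_0^\infty\frac{|\xi|\,d\ell}{|\ell-z|^2}\le\int_0^\infty\frac{2a|\xi|}{a^2+|\xi|^2}\,\frac{da}{(a-|u|)^2+y^2}\le\frac\pi y .$$

Let $\mathbb E_k$ denote expectation over $x_k$ alone. Set $\bar q=\mathbb E_kq$, $\bar r=\mathbb E_kr$ and $\bar\delta=\bar r/(1+\bar q)$. These depend only on $S_k$ and $\Sigma$, and $|\bar q|\le\|G_k\|\le1/16$.

Applying (A) to real and imaginary parts gives $\operatorname{Var}(x^\top Ax)\le K\|A\Sigma\|_F^2$ for complex symmetric $A$. Since $|\xi|\,\|G_k\|\le1/y$,
$$\mathbb E_k|q-\bar q|^2\le\frac{K\|G_k\Sigma\|_F^2}{n^2},\qquad\mathbb E_k|r-\bar r|^2\le\frac{K\|G_k\Sigma\|_F^2}{n^2y^2}.$$
We also have the identities
$$(1+\bar q)(\delta-\bar\delta)=(r-\bar r)-\delta(q-\bar q),$$
$$(1+\bar q)\,\mathbb E_k(\delta-\bar\delta)=-\mathbb E_k\big[(\delta-\bar\delta)(q-\bar q)\big].$$
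The second follows by applying $\mathbb E_k$ to the first. Use $|\delta|\le\pi/y$ in the first identity and Cauchy–Schwarz in the second. This gives
$$\mathbb E|\delta-\bar\delta|^2\le\frac{Cv_k}{ny^2},\qquad|\mathbb E(\delta-\bar\delta)|\le\frac{Cv_k}{ny}.\tag{5}$$

Write $m=(\xi\operatorname{tr}G_k-\bar\delta)-(\delta-\bar\delta)$. The first bracket does not involve $x_k$. The Efron–Stein inequality, (5) and (4) therefore give $\int\operatorname{Var}(m)\,du\le Cy^{-3}$.

Next replace the observations by Gaussian ones, one at a time. At the $k$th replacement the first bracket is unchanged. Hence
$$|\mathbb Em-m_0|\le\frac C{ny}\sum_kv_k,$$
where $v_k$ refers to the $k$th hybrid sample. By (4), $\int|\mathbb Em-m_0|^2du\le Cy^{-5}$. Altogether,
$$\int\mathbb E|m-m_0|^2\,du\le Cy^{-3}.\tag{6}$$

**Step 3: stability.** Call $\kappa\in\mathbb C$ *admissible* if $|\kappa-1|\le2/(y|\xi|)$. By (2), $\kappa_0$ is admissible, and so is $\kappa_S$ on $\mathcal G$.

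For $\ell\ge0$, (1) gives
$$\ell\le|\ell-z|+|\xi|^2\le\frac{2|\xi|}y|\ell-z| .$$
For admissible $\kappa$ it follows that $|\kappa\ell-z|\ge(1-4/y^2)|\ell-z|\ge\frac12|\ell-z|$. Thus $\Pi_\kappa=(\kappa\Sigma-z)^{-1}$ exists, and
$$\|\Pi_\kappa\|\le\frac2{y|\xi|},\qquad\|\Pi_\kappa\Sigma\|\le\frac{4|\xi|}y.\tag{7}$$

By (2), $\kappa_S-\kappa_0=-\xi(m-m_0)/n$. So on $\mathcal G$,
$$|\xi\operatorname{tr}(\Pi_{\kappa_S}-\Pi_{\kappa_0})|=|\xi|\,|\kappa_S-\kappa_0|\,|\operatorname{tr}\Pi_{\kappa_S}\Sigma\Pi_{\kappa_0}|\le4y^{-2}|m-m_0| .$$
Consequently, on $\mathcal G$,
$$|\rho|\le2|m-m_0|+|m_0-\xi\operatorname{tr}\Pi_{\kappa_0}|.\tag{8}$$

**Step 4: the Gaussian mean.** In this step the sample is Gaussian. Integration by parts gives
$$\mathbb E[x_kx_k^\top G]=\Sigma\,\mathbb E\Big[G-\tfrac1n(x_k^\top Gx_k)G-\tfrac1nGx_kx_k^\top G\Big].$$
Average over $k$ and use $SG=I+zG$:
$$(\kappa_0\Sigma-z)\,\mathbb EG=I-\Sigma\,\mathbb E[(\kappa_S-\kappa_0)G]+\tfrac1n\Sigma\,\mathbb E[GSG].$$
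Multiply by $\xi\Pi_{\kappa_0}$ and take the trace. Let $\ell_i$ now be the eigenvalues of $S$. By (1) and (7),
$$|\operatorname{tr}\Pi_{\kappa_0}\Sigma G|\le\frac{2n}{y^2|\xi|^2},\qquad|\operatorname{tr}\Pi_{\kappa_0}\Sigma GSG|\le\frac{4|\xi|}y\sum_i\frac{\ell_i}{|\xi|^2d_{\ell_i}^2}.$$
Therefore
$$|m_0-\xi\operatorname{tr}\Pi_{\kappa_0}|\le\frac2{y^2}\mathbb E|m-m_0|+\frac4{ny}\,\mathbb E\sum_i\ell_i\,d_{\ell_i}^{-2}.$$

By (1), $\|d_\ell^{-2}\|_{L^2(du)}\le Cy^{-3/2}$, and $\mathbb E\sum_i\ell_i=n$. Minkowski's inequality and (6) show that the right side has $L^2(du)$ norm at most $Cy^{-5/2}$. Together with (6) and (8), this proves the lemma. ∎

## 4. Proof of Theorem 1

Let $s_i=\sqrt{\lambda_i}$ and $N(t)=\operatorname{sgn}(t)\,\#\{i:s_i>|t|\}$. Direct integration gives
$$\Phi_\Sigma(\zeta)=\int_{\mathbb R}\frac{N(t)}{t-\zeta}\,dt .$$
So $\pi^{-1}\operatorname{Im}\Phi_\Sigma(\cdot+i\eta)$ is the convolution of $N$ with the Cauchy density whose Fourier transform is $e^{-\eta|\omega|}$.

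Let $J$ be the probability density proportional to $(\sin(t/4)/t)^4$. It is even and has a finite second moment. Its Fourier transform $\mathcal FJ$ is supported in $[-1,1]$. Put $J_h(t)=h^{-1}J(t/h)$.

**The estimator.** Take $\eta=12\hat\sigma$ and $h=8\eta/\log p$.

1. Obtain $\tilde N$ by applying the Fourier multiplier $e^{\eta|\omega|}\mathcal FJ(h\omega)$ to the $L^2$ function $\pi^{-1}\operatorname{Im}\hat\Phi(\cdot+i\eta)$.
2. Put $\tilde F(t)=\tilde N(t)+2p\int_t^\infty J_h$.
3. For $1\le i\le p$, let $\tilde s_i$ be the Lebesgue measure of $\{t>0:\tilde F(t)>i-\frac12\}$.
4. Let $\hat s$ be the Euclidean projection of $\tilde s$ onto the ball of radius $\sqrt{2\operatorname{tr}S}$. Output $\hat\lambda_i=\hat s_i^2$.

To analyze it, let $\mu=\sum_i(\delta_{s_i}+\delta_{-s_i})$ and
$$F(t)=(\mu*J_h)\big((t,\infty)\big)=(N*J_h)(t)+2p\int_t^\infty J_h .$$
On $\mathcal G$ we have $8\sigma\le\eta\le17\sigma$. The multiplier is bounded by $e^{\eta/h}=p^{1/8}$. By Plancherel's theorem,
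$$\|\tilde F-F\|_{L^2}^2\le p^{1/4}\sigma\mathcal E\quad\text{on }\mathcal G.\tag{9}$$

**Lemma 6.** $\|\tilde s-s\|_2\le Ch\sqrt p+20\|\tilde F-F\|_{L^2}^2$.

*Proof.* The function $F$ decreases continuously and strictly from $2p$ to $0$, and $F(0)=p$. Let $Q=F^{-1}$.

The monotone coupling of $\mu$ and $\mu*J_h$ minimizes quadratic cost. Comparing it with the coupling that adds independent noise gives
$$\sum_{i=1}^p\int_{i-1}^i(Q(a)-s_i)^2\,da\le2ph^2\int t^2J(t)\,dt .$$
Put $e_i=\max\{Q(i-\frac34)-s_i,\ s_i-Q(i-\frac14),\ 0\}$. Since $Q$ is decreasing, $e_i^2\le4\int_{i-1}^i(Q-s_i)^2$. Hence $\|e\|_2\le Ch\sqrt p$.

Let $B_i$ be the set of $t>0$ for which one of the following holds:

- $\tilde F(t)>i-\frac12$ and $F(t)<i-\frac34$;
- $\tilde F(t)\le i-\frac12$ and $F(t)>i-\frac14$.

Then $Q(i-\frac14)-|B_i|\le\tilde s_i\le Q(i-\frac34)+|B_i|$, so $|\tilde s_i-s_i|\le e_i+|B_i|$.

Fix $t$ and let $b=|\tilde F(t)-F(t)|$. If $b\le\frac14$, then $t$ lies in no $B_i$. Otherwise it lies in at most $b+1\le20b^2$ of them, because $i-\frac12$ must lie between $F(t)$ and $\tilde F(t)$. Thus $\sum_i|B_i|\le20\|\tilde F-F\|_{L^2}^2$, and the lemma follows. ∎

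Lemma 6, (9) and Proposition 4 give
$$\mathbb E\,\mathbf 1_{\mathcal G}\|\tilde s-s\|_2\le C\sigma\Big(\frac{\sqrt p}{\log p}+p^{1/4}\Big)\le C\sqrt T\,\frac{\sqrt{p/n}}{\log p}.$$
On $\mathcal G$ the ball in step 4 contains $s$, so projecting does not increase the error. Also, on $\mathcal G$,
$$\|\hat\lambda-\lambda\|_1\le\|\hat s+s\|_2\|\hat s-s\|_2\le3\sqrt T\,\|\hat s-s\|_2 .$$

On every outcome, both $\|\hat\lambda-\lambda\|_1$ and $\sqrt T\|\hat s-s\|_2$ are at most $2(T+\operatorname{tr}S)$. Off $\mathcal G$ this is at most $10|\operatorname{tr}S-T|$, whose mean is at most $CT/\sqrt n$ by (3).

Since $\sqrt p/\log p\ge1$, both bounds of Theorem 1 hold with $\sqrt{p/n}/\log p$ in place of $\varepsilon^{\rm tr}_{n,p}$. They also hold with $1$ in its place, because $\mathbb E\operatorname{tr}S=T$. ∎

## 5. Proof of Theorem 2

If $p\le n$, truncate the estimator of Theorem 1 at $1$. The resulting $\ell_2$ error is at most $2\|\hat s-s\|_2$. The claim follows from $T\le p$ and $\sqrt{p/n}\le2\log(1+\sqrt{p/n})$.

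For $p>n$ we extract moments from $\hat\Phi$. We use the Fejér–Korovkin kernel
$$H_M(\vartheta)=\Big|\sum_{j=1}^Mc_je^{ij\vartheta}\Big|^2,\qquad c_j=\sqrt{\frac2{M+1}}\,\sin\frac{\pi j}{M+1}.$$
It is an even trigonometric polynomial of degree $M-1$. Since $\sum c_j^2=1$ and $\sum c_jc_{j+1}=\cos\frac\pi{M+1}$,
$$0\le H_M\le M,\qquad\int H_M\,\frac{d\vartheta}{2\pi}=1,\qquad\int H_M\sin^2\frac\vartheta2\,\frac{d\vartheta}{2\pi}=\sin^2\frac\pi{2(M+1)}\le\frac3{M^2}.\tag{10}$$

The next lemma is a $W_2$ version of [9, Proposition 1].

**Lemma 7.** Suppose the first $L\ge1$ moments of two probability measures on $[0,1]$ differ by at most $\epsilon$. Then their Wasserstein distance $W_2$ is at most $C/L+C(L6^L\epsilon)^{1/2}$.

*Proof.* Lift both measures to even measures on the circle through the Lipschitz map $w=\sin^2(\vartheta/2)$. By (10), convolution with $H_L$ moves each lift by at most $C/L$ in $W_2$.

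We have $\cos k\vartheta=\mathsf T_k(1-2w)$, where $\mathsf T_k$ is the Chebyshev polynomial. As a polynomial in $w$, this has alternating coefficients whose absolute values sum to $\mathsf T_k(3)\le6^k$. So the two smoothed densities differ by at most $2L6^L\epsilon$. On the circle, $W_2^2$ is at most $\pi^2$ times the total variation distance. The triangle inequality finishes the proof. ∎

Let $\gamma=p/n>1$, and set
$$R=256\gamma,\qquad L=\Big\lfloor\frac{\log p}{2\log(10^4\gamma)}\Big\rfloor .$$
If $L=0$, then $\varepsilon^{\rm op}_{n,p}\ge c$ and the estimator $0$ suffices. So assume $L\ge1$. Then $1/L\le C\varepsilon^{\rm op}_{n,p}$ and $n\ge\sqrt p$.

Put $w_i=(R+1)\lambda_i/(R+\lambda_i)\in[0,1]$. For complex $|t|\le\frac14$ put $\zeta(t)=i\sqrt R\,(1-t)^{-1/2}$. Then $\operatorname{Im}\zeta(t)\ge12\sqrt\gamma$, and
$$\Phi_\Sigma(\zeta(t))=\Phi_\Sigma(\zeta(0))-\sum_{k\ge1}\frac{t^k}{k(R+1)^k}\sum_iw_i^k .$$

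**The estimator.** If $\operatorname{tr}S>2p$, output $0$. Otherwise $\hat\Phi(\zeta(t))$ is defined for $|t|\le\frac14$. Let $\tilde M_k$ be $-k(R+1)^k$ times its $k$th Taylor coefficient. Choose a nonincreasing $\hat w\in[0,1]^p$ minimizing
$$\max_{1\le k\le L}\Big|\sum_i\hat w_i^k-\tilde M_k\Big| ,$$
and output $\hat\lambda_i=R\hat w_i/(R+1-\hat w_i)$.

We have $\sigma\le\sqrt\gamma$. The mean value inequality on discs of radius $\sqrt\gamma$ therefore gives $|\Delta(\zeta(t))|^2\le\mathcal E$ on $\mathcal G$. By Cauchy's estimate and the minimality of $\hat w$,
$$\max_{k\le L}\frac1p\Big|\sum_i(\hat w_i^k-w_i^k)\Big|\le\frac{2L(4R+4)^L\sqrt{\mathcal E}}p\quad\text{on }\mathcal G .$$

The quantity $p^{-1/2}\|\hat w-w\|_2$ is the $W_2$ distance between the two empirical measures. The map $w\mapsto Rw/(R+1-w)$ is $2$-Lipschitz on $[0,1]$. Moreover, $(24R+24)^L\le(10^4\gamma)^L\le\sqrt p$. Lemma 7 now gives
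$$p^{-1/2}\|\hat\lambda-\lambda\|_2\le C/L+CL\,p^{-1/4}\mathcal E^{1/4}\quad\text{on }\mathcal G .$$

Off $\mathcal G$ the loss is at most $1$, and $\mathbb P(\mathcal G^c)\le4K/\sqrt p$. Take expectations, and use Proposition 4, $L\le\log p$ and $\varepsilon^{\rm op}_{n,p}\ge\log2/\log p$. ∎

## 6. Proof of Theorem 3

We hide many random eigenvalues among a reservoir of eigenvalues equal to $1$, and change their law one eigenvalue at a time.

### One hidden eigenvalue

Fix a dimension $d$ and a number $\theta_*\in(0,1)$. Given a law $\pi$ on $[0,\theta_*]$, draw $\theta\sim\pi$ and an independent uniform unit vector $v\in\mathbb R^d$. Then draw $n$ samples from $N(0,I_d-\theta vv^\top)$. Let $P_\pi$ be the law of the samples.

**Lemma 8.** If $\pi_0$ and $\pi_1$ have the same first $D$ moments, then
$$4\,\mathrm{TV}(P_{\pi_0},P_{\pi_1})^2\le\tau:=\sum_{k>D}a_k\theta_*^{2k},\qquad a_k=\prod_{j=0}^{k-1}\frac{n+2j}{d+2j}.$$

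*Proof.* Let $\mathcal L_{\theta,v}$ be the likelihood ratio with respect to $N(0,I_d)^{\otimes n}$, and take inner products in $L^2$ of that measure. A Gaussian integral gives
$$\langle\mathcal L_{\theta,v},\mathcal L_{\theta',v'}\rangle=\big(1-\theta\theta'(v^\top v')^2\big)^{-n/2}.$$
For independent uniform $v,v'$ we have $\mathbb E(v^\top v')^{2k}=(1/2)_k/(d/2)_k$, where $(\cdot)_k$ is the rising factorial. Expanding the power gives
$$\|\mathcal L_{\pi_0}-\mathcal L_{\pi_1}\|^2=\sum_{k\ge0}\frac{(n/2)_k}{(d/2)_k}\,\frac{(1/2)_k}{k!}\Big(\int\theta^k\,d(\pi_0-\pi_1)\Big)^2\le\tau .$$
Finally, $2\,\mathrm{TV}\le\|\mathcal L_{\pi_0}-\mathcal L_{\pi_1}\|$. ∎

We will use the bounds
$$a_k\le\max\{1,n/d\}^k,\qquad\text{and}\qquad a_k\le\Big(\frac{n+2D}d\Big)^D\ \text{ if }n\le d\text{ and }k\ge D.\tag{11}$$

### Two laws with equal moments

**Lemma 9.** Let $1\le M\le D$ be integers, and let $\mathcal W=\{\sin^2\frac{\pi j}{2D}:0\le j\le D\}$. There are laws $\nu_0,\nu_1$ on $[0,1]$ with the same first $D$ moments and with mean at most $3/M^2$, such that
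$$\nu_0(\mathcal W)=1,\qquad\nu_1\Big\{w:\operatorname{dist}(w,\mathcal W)\ge\frac1{16DM}\Big\}\ge\frac12 .$$

*Proof.* For $\iota\in\{0,1\}$, put mass $H_M(\vartheta)/(2D)$ at each of the $2D$ nodes $\vartheta=\pi(j+\iota/2)/D$ on the circle. Let $\nu_\iota$ be the image of this measure under $w=\sin^2(\vartheta/2)$.

Averaging over either set of nodes integrates trigonometric polynomials of degree less than $2D$ exactly. For $k\le D$, the function $H_Mw^k$ has degree at most $2D-1$. With (10), this gives total mass one, equal moments, and the bound on the mean.

Let $\vartheta\in(0,\pi)$ be a node with $\iota=1$. The nearest point of $\mathcal W$ comes from $\vartheta'=\vartheta\pm\pi/(2D)$. By concavity of the sine on $[0,\pi]$, its distance from $w$ is
$$\sin\frac\pi{4D}\,\sin\frac{\vartheta+\vartheta'}2\ge\frac{\sin\vartheta}{4D}.$$
Negative nodes are symmetric.

At most $8Dt/\pi$ nodes with $\iota=1$ lie within distance $t$ of $\{0,\pi\}$, and each has mass at most $M/(2D)$. For $t=\pi/(8M)$ their total mass is at most $\frac12$. Every other node has $|\sin\vartheta|\ge1/(4M)$. ∎

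### Many hidden eigenvalues

Let $p\ge100$ and $q=\lfloor p/2\rfloor$, and choose $d$ with $q+d-1\le p$. Under *prior* $\iota\in\{0,1\}$, draw $w_1,\dots,w_q$ independently from $\nu_\iota$, and put $\theta_j=\theta_*(1-w_j)$. Independently, draw a uniform orthonormal frame $v_1,\dots,v_q$ in $\mathbb R^{q+d-1}$. Set
$$\Sigma=I_{q+d-1}-\sum_{j=1}^q\theta_jv_jv_j^\top,$$
padded with zeros to dimension $p$.

**Lemma 10.** Suppose that $\tau\le p^{-3}$, and that each prior gives probability at least $0.9$ to a class $\Theta$. Then every estimator satisfies
$$\sup_{\Sigma\in\Theta}\mathbb E\|\hat\lambda-\lambda\|_1\ge c\,\frac{p\,\theta_*}{DM}.$$

*Proof.* Pass from prior $0$ to prior $1$ by changing the law of one $w_j$ at a time. At step $j$, condition on all $(\theta_i,v_i)$ with $i\ne j$. Let $V$ be the orthogonal complement of these $v_i$ in $\mathbb R^{q+d-1}$. It has dimension $d$, and $v_j$ is uniform on its unit sphere.

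The projections of the data onto $V$ and $V^\perp$ are conditionally independent. The second has the same law before and after the step. The first follows the model of Lemma 8. By convexity of total variation and the triangle inequality, the laws of the data under the two priors are within $q\sqrt\tau/2\le0.1$ in total variation.

Let
$$\mathcal A=\{0\}\cup\{1-\theta_*(1-w):w\in\mathcal W\},\qquad\Psi(\lambda)=\sum_i\operatorname{dist}(\lambda_i,\mathcal A).$$
The set $\mathcal A$ contains $0$, $1-\theta_*$ and $1$, and $\Psi$ is $1$-Lipschitz in $\ell_1$. Under prior $0$, $\Psi(\lambda)=0$. Under prior $1$, Lemma 9 and Hoeffding's inequality give
$$\Psi(\lambda)\ge\Gamma:=\frac{q\theta_*}{64DM}$$
with probability at least $1-e^{-q/8}\ge0.9$.

Consider the test that chooses prior $1$ when $\Psi(\hat\lambda)\ge\Gamma/2$. By the total variation bound, its two error probabilities sum to at least $0.9$. They also sum to at most
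$$0.3+2\sup_{\Sigma\in\Theta}\mathbb P\big(\|\hat\lambda-\lambda\|_1\ge\Gamma/2\big).$$
So this supremum is at least $0.3$, which proves the lemma. ∎

### The class $\frac12I\preceq\Sigma\preceq I$

The samples generated by $\Sigma=(1-\frac1{2\sqrt{np}})I$ and by $\Sigma=I$ have Kullback–Leibler divergence at most $1/8$. Le Cam's two-point bound gives a risk per eigenvalue of at least $c/\sqrt{np}$. This settles all $p$ below any fixed constant, so assume that $p$ is large.

Take $d=p-q+1\in[p/2,p]$ and $M=1$. In both cases below $\theta_*\le\frac12$, so both priors are supported in the class.

*Case $n\ge d/8$.* Take $\theta_*=\frac12\sqrt{d/(8n)}$ and $D=\lceil2\log_2p\rceil$. By (11), $a_k\theta_*^{2k}\le4^{-k}$, so $\tau\le p^{-4}$. Lemma 10 gives a risk per eigenvalue of at least $c\sqrt{p/n}/\log p\ge c\,\varepsilon^{\rm op}_{n,p}$.

*Case $n<d/8$.* Put $g=\sqrt{d/n}>\sqrt8$. Take $\theta_*=\frac12$ and $D=\lceil4\log p/\log g\rceil$. For large $p$ we have $D\le\sqrt d$, and hence $(n+2D)/d\le3/g$. By (11),
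$$\tau\le(3/g)^D4^{-D}\le p^{-4}.$$
Lemma 10 gives a risk per eigenvalue of at least $c\log g/\log p$. Since $1+\sqrt{p/n}\le g^2$, this is at least $c\,\varepsilon^{\rm op}_{n,p}$.

### The class $\operatorname{tr}\Sigma\le1$

If $p\le16n$, the claim follows from the previous bound after dividing $\Sigma$ by $p$.

The minimax risk over this class is nondecreasing in $p$, since data can be padded with zeros. Comparison with $p=2$ therefore settles all $n$ below any fixed constant. For large $n$, we have $\varepsilon^{\rm tr}_{n,p}\ge c$ at $p=\lfloor n\log^2n\rfloor$. So it remains to treat large $n$ and $16n<p\le n\log^2n$.

Take
$$d=8n+1,\qquad\theta_*=1-\frac np,\qquad D=\lceil2\log_2p\rceil,\qquad M=\big\lceil\sqrt{p/n}\,\big\rceil .$$
Then $q+d-1\le p$ and $M\le D\le n/2$. By (11),
$$\tau\le\frac{4^{-D}}{1-\theta_*}\le p^{-3}.$$
Under either prior,
$$\mathbb E\operatorname{tr}\Sigma\le8n+q\Big(\frac np+\frac3{M^2}\Big)\le10n .$$
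By Markov's inequality, Lemma 10 applies to $\Theta=\{\operatorname{tr}\Sigma\le100n\}$. It gives a risk of at least $c\sqrt{np}/\log p$. Dividing $\Sigma$ by $100n$ gives the required bound $c\sqrt{p/n}/\log p$. ∎
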